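\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\rot}{\mathsf R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title{A polynomial displacement bound and a Harnack inequality\\ for isotropic planar random walks in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random walks in elliptic i.i.d.\ environments on $\Z^2$ whose law is invariant under a quarter turn, at any strength of the disorder. We prove that the displacement after $n$ steps is at most of order $n^{5/6}$, and at most of order $n^{3/4}$ when the inverse jump probabilities are integrable. In this generality only $o(n)$ was known. The proof goes through crossing estimates of Russo--Seymour--Welsh type and a Harnack inequality, with constants that depend neither on the scale nor on the law of the environment.

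\medskip\noindent
\emph{Keywords:} crossing estimates; decision trees; Harnack inequality; random walk in random environment
\end{abstract}

\section{Introduction}

Bouchet, Ram\'irez and Sabot \cite{BRS} describe the behavior of an elliptic random walk in random environment once it is known to satisfy a ballisticity condition. This article deals with planar walks for which every such condition fails by symmetry. We bound their displacement by a power of the time and we establish the regularity of their harmonic functions, without any small parameter.

We write $|x|$ for the Euclidean norm and $U:=\{e\in\Z^2:|e|=1\}$. An environment $\omega$ assigns to each $x\in\Z^2$ a probability vector $(\omega(x,e))_{e\in U}$. Under the quenched law $P_{x,\omega}$, the walk $(X_n)_{n\ge0}$ starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega(y,e)$. Throughout, the vectors $\omega(x,\cdot)$ are i.i.d.\ under a law $\PP$ which is elliptic, meaning that $\omega(0,e)>0$ a.s.\ for each $e$. The annealed law is $P_x:=\int P_{x,\omega}\,d\PP$.

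Set $B(x,r):=\{y\in\Z^2:|y-x|\le r\}$ and $B_r:=B(0,r)$. For $D\subset\Z^2$, let $T_D:=\min\{n\ge0:X_n\notin D\}$. By ellipticity, $T_D$ is a.s.\ finite when $D$ is finite. Paths are nearest neighbor paths, and we identify a path with its set of sites when convenient. We write $X[m,n]$ for the path $(X_m,\dots,X_n)$. A function $h$ is harmonic in $D$ if $h(x)=\sum_e\omega(x,e)h(x+e)$ for all $x\in D$, and superharmonic in $D$ if this holds with $\ge$. We put $\osc_Dh:=\max_Dh-\min_Dh$. A constant is called \emph{universal} if it depends neither on $\PP$ nor on any scale.

\subsection{Polynomial condition, isotropy condition}

The polynomial condition $(P)_M$ of Berger, Drewitz and Ram\'irez \cite{BDR} requires that, at one large scale $L$, the walk leaves a box through its front face with probability at least $1-L^{-M}$. Combined with the ellipticity conditions of \cite{CR,BRS}, it gives a non-zero velocity and central limit theorems. The authors of \cite{BRS} ask what can be done without it. For uniformly elliptic laws, $(P)_M$ with $M$ large is now known to be equivalent to directional transience, by the theorem of \cite{OAI} and its complement in \cite[Section 8]{RRSW}. This leaves the walks that are transient in no direction. The standard examples are the following.

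\begin{de}
Let $\rot$ be the rotation by $\pi/2$. The law $\PP$ is \emph{isotropic} if $(\omega(0,\rot e))_{e\in U}$ has the same law as $(\omega(0,e))_{e\in U}$.
\end{de}

Invariance under reflections, which is often part of this definition, will not be needed.

Renormalization group computations \cite{DL,F} predict that isotropic walks are diffusive at weak disorder, and that $d=2$ is the critical dimension. In dimensions $d\ge3$ and at weak disorder, Brownian behavior was proved by Bricmont and Kupiainen \cite{BK}; see also \cite{BoZ,BB}. For balanced environments, where the walk is a martingale, there are invariance principles \cite{L,GZ} and a Harnack inequality \cite{BCDG}.

For a general isotropic law on $\Z^2$, the planar zero-one law \cite{ZM} and the law of large numbers \cite{SZ,Z02} give $X_n=o(n)$. To our knowledge no bound of the form $O(n^{1-c})$, and no scale-invariant estimate on harmonic functions, has been published, even under uniform ellipticity.

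\subsection{Displacement and regularity results}

In all the statements of this article, $\PP$ is an elliptic isotropic i.i.d.\ law on $\Z^2$. Our main result is the following.

\begin{theo}[Displacement bound]\label{th:disp}
Set $\nu:=3/4$ if $\EE(\omega(0,e)^{-1})<\infty$ for all $e\in U$, and $\nu:=5/6$ otherwise. There are constants $c,C>0$, depending on $\PP$, such that for all $n\ge1$ and $u\ge0$,
\[
P_0\Bigl(\max_{k\le n}|X_k|\ge u\,n^{\nu}\Bigr)\le Ce^{-cu}.
\]
\end{theo}

In particular $E_0|X_n|^2\le Cn^{2\nu}$, and $|X_n|=O(n^\nu\log\log n)$ a.s. The proof relies on three further results. The first one is an analogue of the Russo--Seymour--Welsh estimates of percolation \cite{Ru,SW}.

\begin{theo}[Crossing estimate]\label{th:cross}
For each $\eps\in(0,1)$ there are $c>0$ and $L_0$, depending only on $\eps$, with the following property. For every $y\in\R^2$ with $|y|\ge L_0$, with $P_0$-probability at least $c$, the walk reaches $B(y,\eps|y|)$ while staying within distance $\eps|y|$ of the segment $[0,y]$.
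\end{theo}

General estimates of this kind in percolation use positive association \cite{KT}, which is not available here. It is replaced by the fact that two walks are independent until they meet, and that afterwards one of them can follow the other.

\begin{theo}[Harnack inequality, H\"older and Beurling estimates]\label{th:harnack}
There are universal constants $\beta,C>0$ such that, for all $1\le r\le R$, the following hold together with $\PP$-probability at least $1-C(r/R)^\beta$.
\begin{itemize}
\item[(a)] Every $h:B_{R+1}\to[0,\infty)$ harmonic in $B_R$ satisfies $\max_{B_r}h\le C\min_{B_r}h$.
\item[(b)] Every $h:B_{R+1}\to\R$ harmonic in $B_R$ satisfies $\osc_{B_r}h\le C(r/R)^\beta\osc_{B_{R+1}}h$.
\item[(c)] For every path $\Gamma$ from $B_r$ to $B_R^c$ and every $x\in B_r$,
\[
P_{x,\omega}(\text{$X$ leaves $B_R$ without having met $\Gamma$})\le C(r/R)^\beta.
\]
\end{itemize}
Moreover, $\PP$-a.s., a function harmonic in $\Z^2$ is constant if it is non-negative or if it is $o(|x|^\beta)$, and the walk visits every infinite connected set infinitely often.
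\end{theo}

The last result reduces Brownian scaling to the concentration of spatial averages.

\begin{de}
Let $\ell_n\to\infty$. We say that \emph{exit laws self-average along $(\ell_n)$} if
\[
\Var\biggl(\frac1{|S_n|}\sum_{x\in S_n}E_{x,\omega}\bigl[g_n(X_{T_{D_n}})\bigr]\biggr)\longrightarrow0
\]
for all deterministic $g_n:\Z^2\to[0,1]$ and $D_n,S_n\subset B_{\ell_n}$ with $\liminf|S_n|/\ell_n^2>0$.
\end{de}

\begin{theo}[Criterion for a Brownian limit]\label{th:BM}
Assume that exit laws self-average along $(\ell_n)$. Then there are events $\Omega_n$ with $\PP(\Omega_n)\to1$, integers $m_n\to\infty$ and stopping times $0=\sigma^n_0<\sigma_1^n<\cdots$ such that:
\begin{itemize}
\item[(a)] between times $\sigma_j^n$ and $\sigma^n_{j+1}$, the walk stays within $3\ell_n/m_n$ of $X_{\sigma_j^n}$;
\item[(b)] for any $\omega_n\in\Omega_n$, the process $\bigl(\ell_n^{-1}X_{\sigma^n_{\lfloor2m_n^2s\rfloor}}\bigr)_{s\ge0}$ converges in law under $P_{0,\omega_n}$ to a standard planar Brownian motion.
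\end{itemize}
\end{theo}

\begin{rem}
We expect Theorem \ref{th:disp} to hold with $\nu=1/2$, and we do not prove this. We prove neither a lower bound on the displacement nor recurrence. We also do not prove that exit laws always self-average. We show that they do at scales that the walk crosses too quickly, and this is the source of the exponents $3/4$ and $5/6$.
\end{rem}

\subsection{Examples of isotropic random walks}

Any elliptic i.i.d.\ environment becomes isotropic when its vectors $\omega(x,\cdot)$ are turned by independent uniform multiples of $\pi/2$.

For an example with strong disorder, let each site choose a uniform direction, give it weight $1-3\eta$, and give weight $\eta$ to the three others, with $\eta\in(0,1/4)$. This walk is neither balanced nor reversible. Theorem \ref{th:disp} applies with $\nu=3/4$, and the constants of Theorems \ref{th:cross} and \ref{th:harnack} are uniform as $\eta\to0$. The Dirichlet environments with equal weights are also isotropic. They have $\nu=3/4$ when the common weight exceeds $1$, and $\nu=5/6$ otherwise.

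\section{First tools for the proofs}

This section gathers a way of splicing two walks, two facts on planar paths, and a sufficient condition for the Harnack inequality in a fixed environment.

\subsection{Two walks in the same environment}

Consider two walks $X$ and $Y$ with given starting points. We denote by $\mathbf P$ their averaged law when they move in the same environment, independently given that environment. We denote by $\mathbf Q$ their averaged law when they move in two independent environments.

The next lemma is standard; see for instance \cite[Section 3.3]{BZ}. The idea of using planarity to force two walks to cross is due to Zerner and Merkl \cite{ZM,Z07}.

\begin{lemma}\label{le:contact}
Move the two walks one step at a time, by a rule which decides, from the steps already made, which walk moves next and when to stop. The rule may also use independent auxiliary randomness. Assume that it stops a.s., and that it never moves a walk out of a site out of which the other walk has moved. Then the resulting pair of paths has the same law under $\mathbf P$ and $\mathbf Q$.
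\end{lemma}

\begin{proof}
Condition on the auxiliary randomness. Let $\omega_\gamma$ be the product of the jump probabilities along a path $\gamma$. A possible outcome $(\gamma,\gamma')$ has probability $\EE(\omega_\gamma\omega_{\gamma'})$ under $\mathbf P$ and $\EE(\omega_\gamma)\EE(\omega_{\gamma'})$ under $\mathbf Q$. These agree because $\omega_\gamma$ and $\omega_{\gamma'}$ depend on disjoint sets of sites.
\end{proof}

Let $D_1,\dots,D_n$ be finite sets and $A\subset\Z^2$. A trajectory \emph{follows} $(D_1,\dots,D_n;A)$ if there are times $0=t_0\le\dots\le t_n$ such that $X[t_{i-1},t_i]\subset D_i$ for each $i$ and $X_{t_n}\in A$. We always take $t_n$ as small as possible.

\begin{lemma}[Splicing]\label{le:splice}
Let $D_0$ be a finite set, disjoint from $D_2,\dots,D_n$. Let $q$ be the $\mathbf Q$-probability that $Y$ follows $(D_1,\dots,D_n;A)$ and that $X$, started at $x$, meets $Y[0,t_n]$ before leaving $D_0$. Then
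\[
P_x\bigl(X\text{ follows }(D_0,D_1,\dots,D_n;A)\bigr)\ge q^2/4.
\]
\end{lemma}

\begin{proof}
Run $Y$ until time $t_n$ or until it leaves $\bigcup_{i\ge1}D_i$. Then run $X$ until it meets the path of $Y$ or leaves $D_0$. By Lemma \ref{le:contact}, the event defining $q$ also has $\mathbf P$-probability $q$. On this event the meeting point $z$ lies in $D_0$, so $z\in Y[0,t_1]$.

Let $h(y)$ be the $P_{y,\omega}$-probability of following $(D_1,\dots,D_n;A)$. Let $\sigma$ be the first time at which $h(Y_\sigma)<q/2$. If $Y$ follows $(D_1,\dots,D_n;A)$ with $t_1\ge\sigma$, then $Y_{\sigma+\cdot}$ follows it too. By the strong Markov property, this has probability at most $q/2$. Hence, with $\mathbf P$-probability at least $q/2$, the event defining $q$ occurs with $h(z)\ge q/2$. Given $\omega$ and $Y$, we apply the strong Markov property to $X$ at the meeting time.
\end{proof}

\subsection{Some results on planar paths}

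Two lattice paths which intersect as plane curves share a site. We write $u\wedge v:=\det(u,v)$ and $\Gamma-\Gamma':=\{x-x':x\in\Gamma,\,x'\in\Gamma'\}$. Thus $z+\Gamma'$ meets $\Gamma$ exactly when $z\in\Gamma-\Gamma'$. A \emph{chord} of a path is a difference of two of its sites. The next lemma is a lattice form of a classical bound on the area of the sum of two curves.

\begin{lemma}\label{le:mink}
If the paths $\Gamma$ and $\Gamma'$ have chords $u$ and $v$, then $|\Gamma-\Gamma'|\ge|u\wedge v|$.
\end{lemma}

\begin{proof}
Assume $u\wedge v\ne0$ and fix $z\in\Z^2$. The set $\Gamma+\Z u$ contains a bi-infinite path running along the line $\R u$, at bounded distance from it. Likewise $z+\Gamma'+\Z v$ contains one running along $\R v$. These two paths meet. So $\Gamma-\Gamma'$ intersects every coset of $\Z u+\Z v$ in $\Z^2$, and there are $|u\wedge v|$ cosets.
\end{proof}

We will combine this with the inequality
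\begin{equation}\label{eq:wedge}
|u\wedge v|+|u\wedge\rot v|\ge|u|\,|v|.
\end{equation}

Let $s\ge1000$. A \emph{staircase of step $s$} is a polygonal line $z_0,\dots,z_n$ in $\R^2$ whose sides have length $s$, such that consecutive sides are perpendicular and non-consecutive sides are at distance at least $s$. A \emph{ring of step $s$} is a square $z_0,\dots,z_4=z_0$ with side $s$ and center $0$. Any three consecutive sides of a ring form a staircase.

In both cases, prolong the side $[z_{i-1},z_i]$ by $s/10$ at each end, to get an oriented segment $[a_i,b_i]$. Let $D_i$ be the set of sites within $s/100$ of this segment, and put $A_i:=B(b_i,s/100)$. The sets $D_i$ of non-consecutive sides are disjoint.

Let $z$ be an endpoint of side $i$. A path in $D_i$ \emph{passes} $z$ if it has a site on each side of $z$, at distance at least $s/20$ from $z$. It then crosses, in the direction of side $i$, the square with center $z$ and half-side $s/25$. Consequently,
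\begin{equation}\label{eq:pass}
\text{a path in $D_i$ and a path in $D_{i+1}$ which both pass $z_i$ must meet.}
\end{equation}

For a ring, all the $D_i$ lie in $B_s\setminus B_{s/4}$. Consider a closed path made of an arc in $D_1\cup D_2\cup D_3$ from $D_4\cap D_1$ to $D_3\cap D_4$, followed by an arc in $D_4$. It winds once around $B_{s/4}$, so it meets every path from $B_{s/4}$ to $B_s^c$.

\subsection{Loops and harmonic functions}

It is classical that a planar walk which makes loops around annuli satisfies a Harnack inequality. We need a version in which the loop is shared among several walks.

\begin{de}
Trajectories $X^1,\dots,X^k$ \emph{carry a loop} in $B_R\setminus B_r$ if there are times $s_i\le t_i$, smaller than the exit time of $X^i$ from $B_R\setminus B_r$, such that:
\begin{itemize}
\item $X^i_{t_i}=X^{i+1}_{s_{i+1}}$ for all $i$, with indices taken modulo $k$;
\item the loop $\bigcup_iX^i[s_i,t_i]$ meets every path from $B_r$ to $B_R^c$.
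\end{itemize}
The annulus is \emph{$q$-good} for $\omega$ if, for some $k\le4$ and some starting points, $k$ independent walks in the environment $\omega$ carry a loop in it with probability at least $q$.
\end{de}

Being $q$-good depends only on the environment in the annulus.

\begin{lemma}\label{le:good}
Assume that $B_R\setminus B_r$ is $q$-good, and set $\gamma:=(q/21)^5$. Let $h:B_{R+1}\to\R$.
\begin{itemize}
\item[(a)] If $h\ge0$ is superharmonic in $B_R$, and $h\ge1$ on $\Gamma\cap B_R$ for some path $\Gamma$ from $B_r$ to $B_R^c$, then $h\ge\gamma$ on $B_r$.
\item[(b)] If $h\ge0$ is harmonic in $B_R$, then $\min_{B_r}h\ge\gamma\max_{B_r}h$.
\item[(c)] If $h$ is harmonic in $B_R$, then $\osc_{B_r}h\le(1-\gamma)\osc_{B_{R+1}}h$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $\eps:=q/21$. For $i\le k$ and $0\le j\le4$, consider the event that $X^i$, before leaving the annulus, visits a site where $h<\eps^{j+1}$ and later a site where $h\ge\eps^j$. By the maximal inequality for non-negative supermartingales, it has probability at most $\eps$. Since $20\eps<q$, there are trajectories which carry a loop and for which none of these events occurs.

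The loop meets $\Gamma$, say on its $i$th arc. Then $h\ge\eps$ at the first site of this arc, which is the last site of arc $i-1$. Hence $h\ge\eps^2$ on the whole of arc $i-1$. Going backwards around the loop until we return to arc $i$, we find that $h\ge\eps^{k+1}\ge\gamma$ on the whole loop. A walk started in $B_r$ meets the loop before leaving $B_R$. Optional stopping gives $h\ge\gamma$ on $B_r$.

(b) Let $x$ maximize $h$ over $B_r$. By the maximum principle, the connected component of $x$ in $\{h\ge h(x)\}$ is not contained in $B_R$. If $h(x)>0$, apply (a) to $h/h(x)$.

(c) Apply (b) to $h-\min_{B_{R+1}}h$.
\end{proof}

\section{Proofs of Theorems \ref{th:cross} and \ref{th:harnack}}

Here is the idea. Suppose that the walk from $x$ reaches a target with probability bounded below. By Lemma \ref{le:mink}, there is a point behind $x$ from which an independent walk meets its path with probability bounded below. By Lemma \ref{le:splice}, the walk from that point reaches the target too. Iterating, we obtain a thin tube in some direction that we do not control. Its rotations are then assembled into staircases and rings.

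\subsection{Construction of a thin tube}

\begin{prop}\label{pr:tube}
For each $\eps\in(0,1)$ there are $c>0$ and $L_0$, depending only on $\eps$, with the following property. For every $L\ge L_0$ there is $v\in\Z^2$ with $cL\le|v|\le L$ such that, with $P_0$-probability at least $c$, the walk reaches $B(v,\eps|v|)$ while staying within distance $\eps|v|$ of $[0,v]$.
\end{prop}

\begin{proof}
Fix $r\ge1000$. In the first two steps, the constants are universal.

\smallskip
\emph{First step.} Choice of a direction.

Let $X$ be the walk from $0$, stopped when it first has norm at least $r$, and let $w$ be its endpoint. Let $X^{\rm end}$ be the part of $X$ that begins at the last time at which $X$ is at distance at least $r/100$ from $w$. Then $X^{\rm end}\subset B(w,r/50)$. The chord $u$ joining its extremities satisfies $|u|\ge r/100$.

Some arc of the unit circle of angle $\pi/6$ contains $w/|w|$ with probability at least $1/12$. Let $l$ be the midpoint of this arc, turned by $\pi/4$. When $w/|w|$ is in the arc, both $w\cdot l$ and $\rot w\cdot l$ are at least $r/2$. Since $\rot X$ has the same law as $X$, inequality \eqref{eq:wedge} gives
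\begin{equation}\label{eq:probe}
E_0\bigl[|u\wedge u'|\,;\,w\cdot l\ge r/2\bigr]\ge cr^2\qquad\text{whenever }|u'|\ge r/100.
\end{equation}

\emph{Second step.} Moving the starting point backwards.

Set $H:=\{z\in\Z^2:z\cdot l\ge r/2\}$. We construct sites $x_0=0,x_1,x_2,\dots$ and universal numbers $p_j>0$ such that, with $\Delta_j:=\bigcup_{i\le j}B(x_i,r+1)$,
\begin{equation}\label{eq:chain}
|x_{j+1}-x_j|\le2r,\qquad(x_j-x_{j+1})\cdot l\ge r/4,\qquad P_{x_j}\bigl(\text{the walk follows }(\Delta_j;H)\bigr)\ge p_j.
\end{equation}
We can take $p_0=1/12$. Assume that $x_0,\dots,x_j$ are constructed, and let $Y$ be a walk from $x_j$, independent of $X$. Let $Y^{\rm init}$ be its initial part, up to the first time it is at distance at least $r/100$ from $x_j$. This part lies in $B(x_j,r/50)$, and so it ends before $Y$ reaches $H$.

If $x\in Y^{\rm init}-X^{\rm end}$, then $x+X$ meets $Y^{\rm init}$, and $|x-(x_j-w)|\le r/25$. If also $w\cdot l\ge r/2$, then $x$ belongs to
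\[
\Sigma:=\{x\in B(x_j,2r):(x_j-x)\cdot l\ge r/4\}.
\]
By Lemma \ref{le:mink} and \eqref{eq:probe},
\[
\sum_{x\in\Sigma}\mathbf Q\bigl(Y\text{ follows }(\Delta_j;H),\ x+X\text{ meets }Y^{\rm init}\bigr)\ge cp_jr^2.
\]
As $|\Sigma|\le Cr^2$, one term is at least $c'p_j$. Let $x_{j+1}$ be the corresponding site. Lemma \ref{le:splice}, with $n=1$ and $D_0=B(x_{j+1},r+1)$, gives \eqref{eq:chain} with $p_{j+1}=(c'p_j)^2/4$.

\smallskip
\emph{Third step.} Extraction of a straight piece.

We use a standard pigeonhole argument over scales. Let $K$ be a large integer and $N:=K^K$. For $0\le m\le K$, put
\[
\lambda_m:=\max_{0\le i\le N-K^m}\frac{|x_{i+K^m}-x_i|}{rK^m}\in[1/4,2].
\]
There is an $m<K$ with $\lambda_m\le8^{1/K}\lambda_{m+1}$. Let $i$ attain the maximum defining $\lambda_{m+1}$, and set $j:=i+K^{m+1}$ and $v:=x_i-x_j$. Then $|v|\ge rK^{m+1}/4$. Cutting $[i,j]$ into $K$ equal intervals, we get for $i\le k\le j$
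\[
|x_i-x_k|+|x_k-x_j|\le rK^{m+1}\lambda_m+4rK^m\le(8^{1/K}+16/K)|v|.
\]
So these $x_k$ lie in a thin ellipse with foci $x_i$ and $x_j$. We fix $K=K(\eps)$ so large that they are within $\eps|v|/2$ of $[x_i,x_j]$, and that $10r\le\eps|v|/2$.

Take a trajectory from $x_j$ that follows $(\Delta_j;H)$. Stop it at its first site $z$ with $z\cdot l\ge x_i\cdot l$, which comes before $H$. By \eqref{eq:chain}, it has visited only balls $B(x_k,r+1)$ with $i-4\le k\le j$, and it ends in such a ball with $|k-i|\le4$. It has therefore stayed within $\eps|v|$ of $[x_i,x_j]$, and it ends in $B(x_i,\eps|v|)$. This has probability at least $\min_{j\le N}p_j$. Finally $r\le|v|\le2Nr$, and we choose $r=L/(2N)$.
\end{proof}

\subsection{Staircases}

Let $L$ be larger than a universal constant. Let $v$ be given by Proposition \ref{pr:tube} with $\eps=1/1000$, and set $s:=|v|/2$.

\begin{lemma}\label{le:stair}
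Consider a staircase of step $s$ with $n$ sides, each parallel to $v$ or to $\rot v$. The walk started at a site closest to $a_1$ follows $(D_1,\dots,D_n;A_n)$ with annealed probability at least $c_n$, where $c_n>0$ depends only on $n$.
\end{lemma}

\begin{proof}
For $n=1$, translate and rotate the event of Proposition \ref{pr:tube}. Stop the walk when its projection on the line $(a_1b_1)$ first reaches or passes $b_1$. This is possible since $|b_1-a_1|=1.2s$ and $|v|=2s$. The walk has stayed in $D_1$ and is then in $A_1$.

For $n\ge2$, let $X$ start near $a_1$ and follow $(D_1;A_1)$, and let $Y$ start near $a_2$ and follow $(D_2,\dots,D_n;A_n)$. By induction this has $\mathbf Q$-probability at least $c_1c_{n-1}$. The path of $X$ and the first stage of $Y$ both pass $z_1$, so they meet by \eqref{eq:pass}. Since $D_1$ is disjoint from $D_3,\dots,D_n$, Lemma \ref{le:splice} applies and we can take $c_n=(c_1c_{n-1})^2/4$.
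\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cross}]
Take $L=\eps|y|/10$. One of the four vectors $\pm v/|v|$, $\pm\rot v/|v|$, call it $f$, makes an angle at most $\pi/4$ with $y$. In the frame $(f,\rot f)$, the line $\R y$ has slope in $[-1,1]$.

Start from $z_0=sf/10$, so that $a_1=0$. Alternate a side $sf$ and a side $\pm s\rot f$, always choosing the sign that points towards the line. Stop at the first vertex whose abscissa is at least that of $y$. This is a staircase, and its vertices are at vertical distance at most $2s$ from the line. Hence the $D_i$ are within $5s\le\eps|y|$ of $[0,y]$, and $A_n\subset B(y,5s)$. The number of sides is at most $2|y|/s+2$, which is bounded in terms of $\eps$. We conclude by Lemma \ref{le:stair}.
\end{proof}

\subsection{Construction of loops}

\begin{prop}\label{pr:loop}
There are universal $q,\theta\in(0,1)$ and $L_0\ge1$ such that, for $L\ge L_0$, the annulus $B_L\setminus B_{\theta L}$ is $q$-good with $\PP$-probability at least $q$.
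\end{prop}

\begin{proof}
Take a ring of step $s$ with sides parallel to $v$ and $\rot v$. For a universal $\theta$, we have $B_s\setminus B_{s/4}\subset B_L\setminus B_{\theta L}$. Start $X$ at a site closest to $a_1$ and $Y$ at a site closest to $a_4$. Explore them as follows, stopping altogether if one of them leaves $\bigcup_iD_i$.
\begin{enumerate}
\item Run $X$ until it enters $D_3$.
\item Run $Y$ until it meets the path of $X$.
\item Resume $X$ until it is at a site out of which $Y$ has moved.
\end{enumerate}
This rule satisfies the assumption of Lemma \ref{le:contact}.

By Lemma \ref{le:stair}, with $\mathbf Q$-probability at least $c_3c_1$, the walk $X$ follows $(D_1,D_2,D_3;A_3)$, with times $t_1\le t_2\le t_3$, and $Y$ follows $(D_4;A_4)$. We check that the explored paths then carry a loop.

Phase 1 ends at a time in $(t_1,t_2]$, since $D_1\cap D_3=\emptyset$. So the path of phase 1 lies in $D_1\cup D_2$ and contains $X[0,t_1]$, which passes $z_0$. By \eqref{eq:pass}, phase 2 ends before $Y$ has left $D_4$. It ends at a site of $D_4\cap D_1$, because $D_4\cap D_2=\emptyset$. By then $Y$ has passed $z_3$.

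In phase 3, and up to time $t_3$, the walk $X$ stays in $D_2\cup D_3$. Moreover $X[t_2,t_3]$ passes $z_3$. By \eqref{eq:pass} again, phase 3 ends by time $t_3$, at a site of $D_3\cap D_4$. We have found an arc of $X$ in $D_1\cup D_2\cup D_3$ from $D_4\cap D_1$ to $D_3\cap D_4$, and an arc of $Y$ in $D_4$ which closes it. This is a loop.

By Lemma \ref{le:contact}, $X$ and $Y$ carry a loop with $\mathbf P$-probability at least $2q:=c_3c_1$. So the quenched probability of this event is at least $q$ with $\PP$-probability at least $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:harnack}]
Set $L_j:=(2/\theta)^j\max(r,L_0)$ for $j\ge1$. The annuli $B_{L_j}\setminus B_{\theta L_j}$ surround $B_r$, and $\theta L_{j+1}\ge L_j+1$. They are disjoint, so they are $q$-good independently, each with probability at least $q$.

Let $J$ be the number of indices with $L_j\le R$, so that $J\ge c\log(R/r)-C$. If $J=0$, then $R/r$ is bounded and there is nothing to prove. Otherwise, with probability at least $1-e^{-cJ}$, at least $qJ/2$ of these $J$ annuli are good. On this event, (a) follows from Lemma \ref{le:good}(b) in one good annulus, and (b) follows from Lemma \ref{le:good}(c) in all of them.

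For (c), apply Lemma \ref{le:good}(a) to the probability of meeting $\Gamma$ before leaving $B_{L_j}$. For a good annulus, this probability is at least $\gamma$ from every site of $B_{\theta L_j}$. The strong Markov property then gives the bound $(1-\gamma)^{qJ/2}$.

By the law of large numbers, a.s., for every integer $r$ the above event holds for all large $R$. Letting $R\to\infty$ in (b) shows that harmonic functions which are $o(|x|^\beta)$ are constant. Applying (a) to $h-\inf h$ shows that non-negative ones are constant. By (c), from any site the walk a.s.\ meets any given infinite connected set, and hence it does so infinitely often.
\end{proof}

\section{Proof of Theorem \ref{th:BM}}

Self-averaging turns the annealed estimate of Theorem \ref{th:cross} into a quenched estimate valid with high probability. Then all annuli of size comparable to $\ell_n$ are good, and harmonic functions are equicontinuous. Spatial averages can therefore be replaced by values at single points. We write $\ell$ for $\ell_n$.

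\smallskip
\emph{First step.} There is a universal $q>0$ such that, for each fixed $\rho\in(0,1)$, the annulus $B_{\rho\ell}\setminus B_{\rho\ell/4}$ is $q$-good with probability tending to $1$.

Take a ring of step $s=\rho\ell$. Apply Theorem \ref{th:cross} with $y=b_i-a_i$ and $\eps=1/300$. From each $x\in B(a_i,s/300)$, the walk follows $(D_i;A_i)$ with annealed probability at least a universal $c$. The quenched probability of this event is $E_{x,\omega}[g(X_{T_D})]$, with $D=D_i\setminus A_i$ and $g=\mathbf 1_{A_i}$. By self-averaging, with probability tending to $1$, there is for each $i$ a site $x_i\in B(a_i,s/300)$ from which it is at least $c/2$.

With quenched probability at least $q:=(c/2)^4$, four independent walks $X^i$ started at the $x_i$ then all follow $(D_i;A_i)$. Cut each of these four paths at the first time its projection reaches or passes the middle of its side. The second part of $X^i$ and the first part of $X^{i+1}$ both pass $z_i$, so they meet by \eqref{eq:pass}. Thus the four walks carry a loop.

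\smallskip
\emph{Second step.} Moments of the exit point.

Fix an integer $m\ge2$, and put $r:=\ell/m$ and $T:=T_{B_r}$. Apply Lemma \ref{le:good}(c) in the annuli with outer radii $5^{-j}r$, $1\le j\le J$, where $J$ is large in terms of $m$. By the first step, there is $\rho=\rho(m)\in(0,m^{-3}]$ such that, with probability tending to $1$, every $h$ harmonic in $B_r$ satisfies
\[
\osc_{B_{\rho\ell}}h\le m^{-3}\osc_{B_{r+1}}h.
\]
Let $g(y)$ be a monomial of degree $1$ or $2$ in the coordinates of $y/r$, and let $h(x):=E_{x,\omega}[g(X_T)]$. For large $n$ we have $|h|\le2$ on $B_{r+1}$. Let $\bar h$ be the average of $h$ over $B_{\rho\ell}$.

With probability tending to $1$, $h$ is within $4m^{-3}$ of $\bar h$ on $B_{\rho\ell}$. In particular $|\EE\bar h-\EE h(0)|\le4m^{-3}+o(1)$. By self-averaging, $\bar h-\EE\bar h\to0$ in probability. So, with probability tending to $1$,
\[
\bigl|E_{x,\omega}[g(X_T)]-E_0[g(X_T)]\bigr|\le10m^{-3}\qquad\text{for all }x\in B_{\rho\ell}.
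\]
By isotropy, $X_T$ is centered under $P_0$ and its covariance matrix is $\frac12E_0|X_T|^2\,I=\frac12r^2(1+o(1))I$. Hence $\xi:=(X_T-x)/\ell$ satisfies, for all $x\in B_{\rho\ell}$,
\begin{equation}\label{eq:mom}
|E_{x,\omega}\xi|\le Cm^{-3},\qquad\Bigl\|E_{x,\omega}\xi\xi^{\mathsf T}-\frac{I}{2m^2}\Bigr\|\le Cm^{-3},
\end{equation}
with $C$ universal, on an event whose probability tends to $1$.

\smallskip
\emph{Third step.} Conclusion.

Let $[x]$ be a point of the grid $\lfloor\rho\ell\rfloor\Z^2$ closest to $x$, so that $|x-[x]|\le\rho\ell$. Let $\sigma_{j+1}$ be the first time after $\sigma_j$ at which the walk is outside $B([X_{\sigma_j}],r)$. Then $Z_j:=X_{\sigma_j}/\ell$ is a Markov chain under $P_{0,\omega}$, and statement (a) holds with $m$ in place of $m_n$.

The number of grid points in $B_{2m\ell}$ is bounded in terms of $m$. By stationarity and a union bound, with probability tending to $1$, the jumps of $Z$ from all points of norm at most $m$ satisfy \eqref{eq:mom}. This remains true for a sequence $m=m_n\to\infty$ that grows slowly enough, and it defines $\Omega_n$.

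On $\Omega_n$, the jumps of $Z$ are bounded by $3/m_n$. Their means and their matrices of second moments, multiplied by $2m_n^2$, tend to $0$ and to $I$ uniformly on bounded sets. Under these conditions $Z_{\lfloor2m_n^2\,\cdot\,\rfloor}$ converges in law to a standard Brownian motion, by the diffusion approximation for Markov chains \cite[Chapter 7, Corollary 4.2]{EK}. \qed

\section{Proof of Theorem \ref{th:disp}}

We first outline the argument. Let $t(L)$ be the typical time needed to reach distance $L$. A walk that is too fast sees too small a part of the environment, and Proposition \ref{pr:var} below shows that exit laws then self-average. By Theorem \ref{th:BM} the trajectory looks Brownian, so it visits about $\delta^{-2}$ boxes of side $\delta L$. Proposition \ref{pr:saus} shows that each of these boxes costs a time of order $t(\delta L)$. Thus $t(L)$ grows almost quadratically wherever it is much smaller than $L^{1/\nu}$, and this keeps it above a multiple of $L^{1/\nu}$.

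It is convenient to kill the walk. For $t>1$, let $\tau=\tau_t$ be independent of the environment and of the walk, with $P(\tau\ge n)=(1-1/t)^n$ for $n\ge0$. Thus $E(\tau+1)=t$. The walk is \emph{alive} at the times $n\le\tau$, and it is \emph{killed at} $X_\tau$. Set
\[
M_t:=\max_{n\le\tau_t}|X_n|,\qquad\mathcal N_{r,t}:=\bigcup_{n\le\tau_t}B(X_n,r).
\]

\subsection{Bounds for the neighborhood of the trajectory}

For $w:\Z^2\to(0,\infty)$ we write $w(A):=\sum_{y\in A}w(y)$. In this subsection, $c$ and $C$ are universal.

\begin{prop}\label{pr:saus}
Let $\theta\in(0,1)$, $r\ge1/\theta$ and $1<t'\le t$, and assume that $p:=P_0(\theta r\le M_{t'}\le r)>0$. Let $w$ be bounded and such that $w(y)\le2w(y')$ whenever $|y-y'|\le10r$. Then
\[
E_0\bigl[w(\mathcal N_{r,t})\bigr]\le\frac{C}{(\theta p)^2}\,\frac t{t'}\,r^2E_0\bigl[w(X_{\tau_t})\bigr].
\]
\end{prop}

\begin{proof}
Write $\tau=\tau_t$, $\mathcal N=\mathcal N_{r,t}$, $\mathcal A:=E_0w(\mathcal N)<\infty$ and $\mathcal B:=r^2E_0w(X_\tau)$.

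For $y\in\Z^2$, let $W^y$ be a second walk, started at $y$ and killed with parameter $t'$. Call it \emph{successful} if its maximal distance from $y$ while alive belongs to $[\theta r,r]$. Let $q_y$ be the probability that $W^y$ is successful and that $X[0,\tau]$ meets its path. We may run $W^y$ first, and then $X$ up to the meeting. So, by Lemma \ref{le:contact}, $q_y$ is the same under $\mathbf P$ and $\mathbf Q$.

\smallskip
\emph{First step.} We compute under $\mathbf Q$ and show that
\begin{equation}\label{eq:q}
\sum_yw(y)q_y\ge c\theta p(\mathcal A-C\mathcal B).
\end{equation}
Let $\Gamma=X[0,\tau]$, and let $W\subset B_r$ be a path with a chord of length at least $\theta r$. Suppose first that $M_t\ge2r$. Choose a maximal set $\mathcal Z\subset\Gamma$ of sites at mutual distances greater than $6r$. For $z\in\mathcal Z$, the path $\Gamma$ has a piece $\Gamma_z\subset B(z,2r)$ with a chord of length at least $r$. By Lemma \ref{le:mink} and \eqref{eq:wedge},
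\[
|\Gamma_z-W|+|\Gamma_z-\rot W|\ge\theta r^2.
\]
These sets lie in the disjoint balls $B(z,3r)$, while $\mathcal N$ is covered by the balls $B(z,7r)$. Therefore $w(\Gamma-W)+w(\Gamma-\rot W)\ge c\theta\,w(\mathcal N)$. If instead $M_t<2r$, then $w(\mathcal N)\le Cr^2w(X_\tau)$. In both cases,
\[
w(\Gamma-W)+w(\Gamma-\rot W)\ge c\theta\bigl(w(\mathcal N)-Cr^2w(X_\tau)\bigr).
\]
The left side of \eqref{eq:q} is the $\mathbf Q$-expectation of $w(\Gamma-W^0)$ on the event that $W^0$ is successful. As $\rot W^0$ and $W^0$ have the same law, \eqref{eq:q} follows.

\smallskip
\emph{Second step.} We compute under $\mathbf P$ and show that, for every $\lambda\in(0,1)$,
\begin{equation}\label{eq:kill}
P_0\bigl(X_\tau\in B(y,r)\bigr)\ge\lambda\,\frac{t'}t\,\bigl(q_y-\lambda P_0(y\in\mathcal N)\bigr).
\end{equation}
Put $h(x):=P_{x,\omega}(\tau_{t'}<T_{B(y,r)})$. By the strong Markov property, in every environment, $W^y$ is successful and visits $\{h<\lambda\}$ while alive with probability at most $\lambda$. Given $\omega$, this event is independent of $\{y\in\mathcal N\}$. The event defining $q_y$ implies that $y\in\mathcal N$. So, with probability at least $q_y-\lambda P_0(y\in\mathcal N)$, the walk $X$ visits $\{h\ge\lambda\}$ while alive.

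For each $n\ge0$, the function $a\mapsto1-(1-a)^n$ is concave on $[0,1]$ and vanishes at $0$. Hence $P_{x,\omega}(\tau_t<T_{B(y,r)})\ge(t'/t)h(x)$. The strong Markov property at the first visit to $\{h\ge\lambda\}$ gives \eqref{eq:kill}.

\smallskip
\emph{Third step.} Multiply \eqref{eq:kill} by $w(y)$ and sum over $y$. With \eqref{eq:q}, we obtain
\[
C\mathcal B\ge\lambda\,\frac{t'}t\,\bigl(c\theta p(\mathcal A-C\mathcal B)-\lambda\mathcal A\bigr).
\]
Taking $\lambda=c\theta p/2$ proves the proposition.
\end{proof}

For $L>0$, the map $t\mapsto P_0(M_t\ge L)$ is continuous and increases strictly from $0$ to $1$. We define $t(L)$ by
\[
P_0\bigl(M_{t(L)}\ge L\bigr)=1/2.
\]
The function $t(\cdot)$ is non-decreasing. Since $M_t\le\tau_t$, Markov's inequality gives $t(L)\ge L/2$.

\begin{lemma}\label{le:tL}
There are universal positive constants $C$, $a$ and $L_1$ such that, for $L\ge L_1$:
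\begin{itemize}
\item[(a)] $P_0(M_{t(L)}\le\delta L)\le C\sqrt\delta+2/L$ for all $\delta\in(0,1)$;
\item[(b)] $E_0|\mathcal N_{L,t}|\le CL^2\,t/t(L)$ for all $t\ge t(L)$;
\item[(c)] $E_0\exp(aM_{t(L)}/L)\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r\ge2$. For each integer $i$ with $0\le i\le M_t/(4r)$, the trajectory has a site with norm in $[4ir,4ir+1)$. The balls of radius $r$ around these sites are disjoint and contained in $\mathcal N_{r,t}$. In particular $|\mathcal N_{r,t}|\ge crM_t$.

(a) Apply Proposition \ref{pr:saus} with $w=1$, $\theta=1/2$ and $t=t'=t(L)$. As $E_0M_{t(L)}\ge L/2$, it gives
\[
P_0(r/2\le M_{t(L)}\le r)\le C\sqrt{r/L}.
\]
Sum this over $r=2^j$ with $2\le2^j\le2\delta L$, and add $P_0(M_{t(L)}=0)=1/t(L)\le2/L$.

(b) By (a), there are universal $\theta$ and $L_1\ge\max(2,1/\theta)$ such that $P_0(\theta L\le M_{t(L)}\le L)\ge1/4$ for $L\ge L_1$. Apply Proposition \ref{pr:saus} with $w=1$, $r=L$ and $t'=t(L)$.

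(c) Apply it again with the same $\theta$, $r$, $t'$, with $t=t(L)$, and with $w(y)=\exp(a\min(|y|/L,K))$. Here $K$ is arbitrary and $a\le(\log2)/10$. Put $\mu:=\min(M_{t(L)}/L,K)$. The disjoint balls above give
\[
w(\mathcal N_{L,t})\ge cL^2\sum_{0\le i\le\mu/4}e^{4ai}\ge c'L^2(e^{a\mu}-1)/a.
\]
Also $w(X_\tau)\le e^{a\mu}$. Hence $E_0e^{a\mu}-1\le CaE_0e^{a\mu}$, with $C$ independent of $a$ and $K$. Choose $a\le1/(2C)$ and let $K\to\infty$.
\end{proof}

\subsection{Bound for the variance}

The next estimate adapts two inequalities on decision trees. The first step is the hybrid argument of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}. The second step plays the role of the square root bound on the total influence of O'Donnell and Servedio \cite{OS}, with a martingale in place of monotonicity. The two are combined in the same way in \cite{OSSS}, to bound the complexity of monotone Boolean functions.

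\begin{prop}\label{pr:var}
Let $D$ and $S\neq\emptyset$ be finite sets, $g:\Z^2\to[0,1]$ and $t>1$. Put
\[
h(y):=E_{y,\omega}\bigl[g(X_{T_D});\,T_D\le\tau_t\bigr],\qquad F(\omega):=\frac1{|S|}\sum_{y\in S}h(y).
\]
Then $\Var F\le Ct^{2\nu}/|S|$, where $C$ depends only on $\PP$.
\end{prop}

\begin{proof}
Let $I_x$ be the expectation of $|F(\omega)-F(\tilde\omega)|$, where $\tilde\omega$ is obtained from $\omega$ by resampling the site $x$. Note that $I_x=0$ for $x\notin D$.

\smallskip
\emph{First step.} We show that $\Var F\le(t/|S|)\sum_xI_x$.

Simulate the killed walk from a uniform point of $S$ up to time $T_D\wedge\tau$, using auxiliary randomness independent of $\omega$. Read $\omega(x,\cdot)$ only when the walk first has to move out of $x$. Let $x_1,\dots,x_m$ be the sites read, in order, and let $f:=g(X_{T_D})\mathbf 1_{\{T_D\le\tau\}}$. Then $E(f\,|\,\omega)=F(\omega)$. By translation invariance, for every $x$,
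\[
P(x\in\{x_1,\dots,x_m\})\le\frac1{|S|}\sum_{y\in S}P_0(x-y\in X[0,\tau])\le\frac t{|S|}.
\]

Let $\omega'$ be an independent copy of $\omega$. Let $\omega^j$ be equal to $\omega$ on $\{x_{j+1},\dots,x_m\}$ and to $\omega'$ elsewhere. Given everything that the simulation has used, the unread sites are i.i.d. So $(f,\omega^0)$ has the law of $(f,\omega)$, whereas $\omega^m=\omega'$ is independent of $f$. Therefore
\[
\Var F=E\bigl[f\,(F(\omega^0)-F(\omega^m))\bigr]\le\sum_{j\ge1}E\bigl[|F(\omega^{j-1})-F(\omega^j)|;\,j\le m\bigr].
\]
Condition on the auxiliary randomness and on the first $j-1$ values read. This determines whether $j\le m$ and, if so, the site $x_j$. The values read later are i.i.d.\ and independent of $\omega'$. Hence $\omega^{j-1}$ has conditional law $\PP$, and $\omega^j$ is obtained from it by resampling $x_j$. The last sum thus equals $\sum_xP(x\in\{x_1,\dots,x_m\})I_x$.

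\smallskip
\emph{Second step.} We show that $\sum_xI_x\le Ct^{2\nu-1}$.

Set $\vartheta:=1-1/t$, so that $h(x)=\vartheta\sum_e\omega(x,e)h(x+e)$ on $D$ and $h=g$ off $D$. For $x\in D$ we use three quenched quantities:
\begin{itemize}
\item $p_x$, the probability that the walk started uniformly in $S$ visits $x$ while alive and before $T_D$; it does not depend on $\omega(x,\cdot)$;
\item $G_x\ge1$, the mean number of such visits for the walk started at $x$;
\item $V_x:=\vartheta\sum_e\omega(x,e)(h(x+e)-m_x)^2$, where $m_x:=\sum_e\omega(x,e)h(x+e)$.
\end{itemize}
The process $h(X_{n\wedge T_D})\mathbf 1_{\{n\wedge T_D\le\tau\}}$ is a martingale with values in $[0,1]$. When the walk is alive at $x\in D$, the conditional variance of its next increment is at least $V_x$. Hence, in every environment,
\begin{equation}\label{eq:sums}
\sum_{x\in D}p_xG_x\le t,\qquad\sum_{x\in D}p_xG_xV_x\le1.
\end{equation}

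Let $\underline\omega(x):=\min_e\omega(x,e)$, and choose $\kappa>0$ with $\PP(\underline\omega(0)\ge\kappa)\ge1/2$. Given $x$, let $\omega^*$ be obtained from $\omega$ by replacing $\omega(x,\cdot)$ with an independent sample conditioned on $\underline\omega(x)\ge\kappa$. We mark with a star the quantities computed in $\omega^*$. The law of $\omega^*$ has density at most $2$ with respect to $\PP$. So \eqref{eq:sums} gives
\begin{equation}\label{eq:star}
\sum_x\EE(p_xG_x^*)\le2t,\qquad\sum_x\EE(p_xG^*_xV^*_x)\le2.
\end{equation}
By the triangle inequality and the strong Markov property,
\[
I_x\le2\EE|F(\omega)-F(\omega^*)|=2\EE\bigl(p_x|h(x)-h^*(x)|\bigr).
\]
The function $h-h^*$ vanishes off $D$. On $D$ it solves the equation of the killed walk in $\omega$, with a source at $x$ only. This gives
\[
h(x)-h^*(x)=G_x\,\vartheta\sum_e\omega(x,e)\bigl(h^*(x+e)-m_x^*\bigr).
\]
Since $\omega^*(x,e)\ge\kappa$ for each $e$, we deduce that
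\begin{equation}\label{eq:infl}
|h(x)-h^*(x)|\le\min\bigl(1,\,G_x(V_x^*/\kappa)^{1/2}\bigr).
\end{equation}

For a general law, bound the right side by $G_x^{2/3}(V^*_x/\kappa)^{1/3}$. H\"older's inequality, \eqref{eq:sums}, \eqref{eq:star} and $G_x^*\ge1$ give
\[
\sum_xI_x\le2\kappa^{-1/3}\Bigl(\sum_x\EE(p_xG_x)\Bigr)^{2/3}\Bigl(\sum_x\EE(p_xV_x^*)\Bigr)^{1/3}\le Ct^{2/3}.
\]
This is the claim for $\nu=5/6$.

Assume now that $\EE(1/\underline\omega(0))<\infty$. Let $\rho_e$ be the probability that the walk from $x+e$ visits $x$ while alive and before $T_D$. It does not depend on $\omega(x,\cdot)$, and
\[
\frac1{G_x}=\sum_e\omega(x,e)(1-\vartheta\rho_e)\ge\underline\omega(x)\sum_e\omega^*(x,e)(1-\vartheta\rho_e)=\frac{\underline\omega(x)}{G_x^*}.
\]
Moreover $\underline\omega(x)$ is independent of $(p_x,G^*_x,V^*_x)$. By \eqref{eq:infl}, the Cauchy--Schwarz inequality and \eqref{eq:star},
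\[
\sum_xI_x\le2\kappa^{-1/2}\,\EE\bigl(1/\underline\omega(0)\bigr)\sum_x\EE\bigl(p_xG_x^*(V_x^*)^{1/2}\bigr)\le Ct^{1/2}.
\]
This is the claim for $\nu=3/4$.
\end{proof}

\subsection{Bound for $t(L)$}

Set $\zeta:=1/\nu$, and note that $\zeta\le4/3<3/2$.

\begin{lemma}\label{le:growth}
There are $\delta,\eps\in(0,1)$ such that, for all $\ell,L>0$,
\[
\ell\le\eps L\quad\text{and}\quad t(L)\le\eps\ell^{\zeta}\qquad\Longrightarrow\qquad t(\ell)\ge\delta^{-3/2}\,t(\delta\ell).
\]
\end{lemma}

\begin{proof}
The path of a planar Brownian motion, stopped when it leaves the disc of radius $1/2$, has Hausdorff dimension $2$ a.s.\ \cite[Chapter 4]{MP}. So, for all small $\delta$, with probability at least $9/10$ it contains at least $\delta^{-7/4}$ points at mutual distances greater than $3\delta$. Fix such a $\delta$. One more universal smallness condition on it is imposed at the end of the proof.

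Suppose that no $\eps$ works. Then there are $\ell_n$ and $L_n$ such that, with $t_n:=t(L_n)$,
\[
\ell_n/L_n\to0,\qquad t_n/\ell_n^{\zeta}\to0,\qquad t(\ell_n)<\delta^{-3/2}t(\delta\ell_n).
\]
As $t_n>1$, we have $\ell_n\to\infty$.

We claim that exit laws self-average along $(\ell_n)$. Let $D_n,S_n\subset B_{\ell_n}$ and $g_n$ be as in the definition. Killing the walk with parameter $t_n$ changes the average over $S_n$ by at most $P_0(M_{t_n}\le2\ell_n)$ in $L^1(\PP)$. This tends to $0$ by Lemma \ref{le:tL}(a). By Proposition \ref{pr:var}, the variance of the killed average is $O(t_n^{2\nu}/\ell_n^2)$, which also tends to $0$. Both averages lie in $[0,1]$, so the claim follows.

Theorem \ref{th:BM} now applies, and its convergence also holds under $P_0$. Hence, for large $n$, with $P_0$-probability at least $3/4$, the walk visits at least $\delta^{-7/4}$ sites at mutual distances greater than $3\delta\ell_n$ before reaching distance $\ell_n$. With probability $1/2$, the walk killed with parameter $t(\ell_n)$ reaches distance $\ell_n$ alive. Both events occur with probability at least $1/4$. Together with Lemma \ref{le:tL}(b), this gives
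\[
c\,\delta^{-7/4}(\delta\ell_n)^2\le E_0\bigl|\mathcal N_{\delta\ell_n,\,t(\ell_n)}\bigr|\le C(\delta\ell_n)^2\,\frac{t(\ell_n)}{t(\delta\ell_n)},
\]
with $c$ and $C$ universal. If $\delta$ was chosen with $\delta^{1/4}\le c/C$, this contradicts $t(\ell_n)<\delta^{-3/2}t(\delta\ell_n)$.
\end{proof}

We can now conclude the proof of Theorem \ref{th:disp}. We claim that
\begin{equation}\label{eq:final}
c_*:=\inf_{L\ge1}\frac{t(L)}{L^{\zeta}}>0.
\end{equation}
Otherwise, choose $L_n\in[1,n]$ at which $t(L)/L^\zeta$ is at most twice its infimum over $[1,n]$. Then $t(L_n)/L_n^\zeta\to0$, and $L_n\to\infty$ since $t(\cdot)>1$.

Fix an integer $J$. For large $n$, Lemma \ref{le:growth} applies with $L=L_n$ and $\ell=\eps\delta^jL_n$, for every $0\le j<J$. Using it $J$ times, and then the choice of $L_n$, we get
\[
t(L_n)\ge t(\eps L_n)\ge\delta^{-3J/2}\,t(\eps\delta^JL_n)\ge\tfrac12\,\eps^{\zeta}\,\delta^{-(3/2-\zeta)J}\,t(L_n).
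\]
This is impossible for large $J$, and \eqref{eq:final} is proved.

Finally, let $n\ge2$ and $L:=\max(L_1,(n/c_*)^\nu)$. Then $t(L)\ge n$, so that $P(\tau_{t(L)}\ge n)\ge(1-1/n)^n\ge1/4$. The killing time is independent of the walk. By Lemma \ref{le:tL}(c), for all $u\ge0$,
\[
P_0\Bigl(\max_{k\le n}|X_k|\ge uL\Bigr)\le4P_0\bigl(M_{t(L)}\ge uL\bigr)\le8e^{-au}.
\]
Since $L\le Cn^\nu$ and the case $n=1$ is trivial, Theorem \ref{th:disp} follows. \qed

\end{document}
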